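\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\low}{\mathrm{low}}

\begin{document}

\title[A counterexample to Generalized Property R]{A counterexample to Generalized Property R in toroidal $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that many toroidal $3$-manifolds $M$, among them the product of a genus two surface and a circle, contain a framed link of two components whose surgery is $M\#2(S^1\times S^2)$ although no sequence of handle slides turns it into an unlink.
\end{abstract}

\maketitle

Let $M$ be a compact connected oriented $3$-manifold and $L$ a framed link in its interior. The manifold $M_L$ obtained by surgery on $L$ is unaffected by the following operations:

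\noindent (i) Move $L$ by an isotopy.

\noindent (ii) Replace a component by a band sum of it with the framed push-off of another component (a handle slide).

Links related by finitely many of these operations are called \emph{slide equivalent}. A framed link $L$ of $n$ components is an \emph{R-link} if $M_L\cong M\#n(S^1\times S^2)$. The obvious example is the $0$-framed unlink in a ball, and $M$ has \emph{Generalized Property R} if every R-link in $M$ is slide equivalent to it. The Generalized Property R conjecture asserts this for $S^3$ (\cite[Problem 1.82]{Kir}, \cite{GST}). For knots the answer is positive in great generality. Gabai proved it for $S^3$ \cite{Gab}, it holds in $\#k(S^1\times S^2)$ \cite[Theorem 5.1]{MSZ}, and Ni, extending work of Hom and Lidman \cite{HL}, proved it for null-homotopic knots in every closed irreducible $3$-manifold \cite{Ni}. For links, Meier, Schirmer and Zupan verified it in $\#k(S^1\times S^2)$ when the tunnel number is as small as possible \cite[Corollary 1.3]{MSZ}. To our knowledge, no R-link in any $3$-manifold has been shown to violate it.

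In this article we show that Generalized Property R fails, already for two components, in a large class of $3$-manifolds. We also show that $\#2(S^1\times S^3)$ has a handle decomposition with two $2$-handles which handle slides cannot simplify. Our method needs a nontrivial fundamental group, and it does not settle the original conjecture for $S^3$.

The obstruction comes from Barmak's paper \cite{Bar}. He distinguishes two presentations of $\Z\times\Z$ by linearizing their relators and observing that moves on relators act through the subgroup $GE_2$ of $GL_2$, which is proper for the ring $\Z[X^{\pm1},Y^{\pm1}]$ by results of Bachmuth and Mochizuki \cite{BM} and Evans \cite{Eva}. To apply this to surgery we need two further things: a square matrix outside $GE_2$ which is the Jacobian of an actual pair of relators, and attaching circles for those relators whose surgery returns the original $3$-manifold.

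Earlier attempts to obstruct slide equivalence also pass through presentations. Gompf, Scharlemann and Thompson \cite{GST} found R-links in $S^3$ which cannot be slid to the unlink unless certain presentations of the trivial group are Andrews-Curtis trivial. That question remains unresolved; see \cite{Dia} for recent work on related links. In a different direction, Islambouli \cite{Isl} distinguished decompositions of $4$-manifolds by the Nielsen class of their $1$-handles. This cannot detect our closed example, whose fundamental group is free.

For a group $\pi$, let $GE_2(\Z\pi)$ be the subgroup of $GL_2(\Z\pi)$ generated by the elementary matrices and the diagonal matrices with entries in $\pm\pi$. An epimorphism $\psi:\pi\to\Z$ makes $\Z\pi$ a graded ring, whose part of degree $0$ is $P=\Z[\ker\psi]$. If $A$ is a nonzero matrix or column over $\Z\pi$, we write $A_{\low}$ for its nonzero homogeneous component of least degree. The next lemma is a version, for noncommutative group rings, of the amalgam arguments in \cite{BM} and \cite[Chapter II]{Ser}.

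\begin{lemma}\label{low}
Suppose that $P$ has no zero divisors, and let $\xi$ be the first column of a matrix $E\in GE_2(\Z\pi)$. Then $\alpha\,\xi_{\low}=0$ for some row $\alpha$ of a matrix in $GL_2(P)$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the subring of $\Z\pi$ spanned by the elements of nonnegative degree. Taking the component of degree $0$ is a ring homomorphism $\Lambda\to P$, which we denote by a bar. Choose $t\in\pi$ with $\psi(t)=1$ and put
$$\sigma=\begin{pmatrix}0&t\\1&0\end{pmatrix}.$$
Then $\sigma^2$ is the scalar matrix $t$, which commutes with $\sigma$ and normalizes $GL_2(\Lambda)$. The group generated by $GL_2(\Lambda)$ and $\sigma$ contains $\mathrm{diag}(t,1)$ and $\mathrm{diag}(1,t)$. Every elementary matrix is conjugate into $GL_2(\Lambda)$ by a power of one of these, so this group contains $GE_2(\Z\pi)$.

Let $E'=E\,\mathrm{diag}(1,t^N)$, with $N$ so large that $E'_{\low}$ has columns $\xi_{\low}$ and $0$. Write
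$$E'=U_0\,\sigma\,U_1\,\sigma\cdots\sigma\,U_r\,t^m,\qquad U_i\in GL_2(\Lambda),\ m\in\Z,$$
with $r$ minimal. Since $\overline{U}_0t^m$ has no zero column, $r\geq 1$.

Let $q_i\in P$ be the upper right entry of $\overline{U}_i$. We claim that $q_i\neq0$ for $0<i<r$. For any matrix $U=(u_{jk})$ we have
$$\sigma U\sigma^{-1}=\begin{pmatrix}tu_{22}t^{-1}&tu_{21}\\u_{12}t^{-1}&u_{11}\end{pmatrix}.$$
If $q_i=0$, then $\overline{U}_i$ is lower triangular, and so is its inverse because $P$ has no zero divisors. The formula then gives $\sigma U_i\sigma^{-1}\in GL_2(\Lambda)$. Substituting $\sigma U_i\sigma=(\sigma U_i\sigma^{-1})t$ and moving $t$ to the right lowers $r$, a contradiction.

Let $e_1,e_2$ be the standard columns, so that $\overline{\sigma}=e_2e_1^{T}$. The component of degree $0$ of $E't^{-m}$ is
$$(\overline{U}_0e_2)\,q_1q_2\cdots q_{r-1}\,(e_1^{T}\overline{U}_r).$$
It is nonzero, so it equals $E'_{\low}t^{-m}$. It is annihilated on the left by $\alpha=e_1^{T}\overline{U}_0^{-1}$.
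\end{proof}

\begin{definition}
Let $G=\pi*F(a,b)$, where $F(a,b)$ is free on $a,b$. The Fox derivatives relative to $\pi$ are the maps $\partial_a,\partial_b:G\to\Z G$ which satisfy $\partial(uv)=\partial u+u\,\partial v$, vanish on $\pi$, and have $\partial_aa=\partial_bb=1$ and $\partial_ab=\partial_ba=0$. Fix a retraction $\rho:G\to\pi$. The \emph{Jacobian} of a pair $r_1,r_2\in\ker\rho$ is the matrix $J(r_1,r_2)$ over $\Z\pi$ whose $i$-th row is $(\rho\,\partial_ar_i,\ \rho\,\partial_br_i)$.
\end{definition}

\begin{remark}\label{slides}
For $r,r'\in\ker\rho$ and $h\in G$ we have
$$\rho\,\partial(rr')=\rho\,\partial r+\rho\,\partial r',\qquad \rho\,\partial(hrh^{-1})=\rho(h)\,\rho\,\partial r.$$
Call two pairs \emph{$Q$-equivalent} if they are related by inverting an entry, conjugating an entry, and multiplying one entry by the other. The Jacobians of $Q$-equivalent pairs differ by left multiplication by an element of $GE_2(\Z\pi)$. If a $3$-manifold has fundamental group $G$, then slide equivalent links of two components in it represent $Q$-equivalent pairs.
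\end{remark}

\begin{lemma}\label{aut}
Suppose that $\pi$ is nontrivial, freely indecomposable and not infinite cyclic. If $\phi$ is an automorphism of $G$ with $\phi(a),\phi(b)\in\ker\rho$, then $J(\phi(a),\phi(b))\in GE_2(\Z\pi)$.
\end{lemma}

\begin{proof}
Call \emph{Nielsen automorphisms} those which fix $\pi$ pointwise and send $(a,b)$ to $(b,a)$, $(a^{-1},b)$, $(ba,b)$ or $(ha,b)$ with $h\in\pi$. By the theorem of Fouxe-Rabinovitch \cite{FR} (see also \cite{Gil}), $\mathrm{Aut}(G)$ is generated by these, the automorphisms of $\pi$ extended by the identity on $a$ and $b$, and the automorphism which conjugates $\pi$ by $a$ and fixes $a$ and $b$. The last one is an inner automorphism times a product of Nielsen automorphisms. Moreover, the automorphisms of $\pi$ normalize the group generated by the Nielsen automorphisms. Hence $\phi$ is the composition of an automorphism of $\pi$, followed by a product $\nu$ of Nielsen automorphisms, followed by an inner automorphism. By Remark \ref{slides} we may assume $\phi=\nu$.

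The pair $(\nu(a),\nu(b))$ is obtained from $(a,b)$ by repeatedly replacing $(u,v)$ with $(v,u)$, $(u^{-1},v)$, $(vu,v)$ or $(hu,v)$. Since $\partial(u^{-1})=-u^{-1}\partial u$, $\partial(vu)=\partial v+v\,\partial u$ and $\partial(hu)=h\,\partial u$, each step multiplies the matrix of derivatives on the left by an element of $GE_2(\Z G)$. That matrix is initially the identity. Applying $\rho$ gives the result.
\end{proof}

\noindent Here is our main result.

\begin{theorem}\label{main}
Let $M$ be a compact connected oriented irreducible $3$-manifold whose boundary is empty or incompressible. Suppose that $M$ contains an incompressible torus $T$ and a loop $g$, disjoint from $T$, whose class in $H_1(M;\Q)$ is not in the image of $H_1(T;\Q)$. Then $M$ contains an R-link of two null-homotopic components which is not slide equivalent to the unlink.
\end{theorem}

The torus may be parallel to the boundary. The hypotheses hold for $\Sigma\times S^1$ when $\Sigma$ is a closed orientable surface of genus at least two. They hold for every closed irreducible toroidal $M$ with $b_1(M)\geq4$, since the loops in $M-T$ span a subspace of codimension at most one in $H_1(M;\Q)$. They also hold for the exterior of every nonsplit link in $S^3$ with at least three components. By Ni's theorem, two components is the least possible for a null-homotopic example in closed $M$.

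Let $\pi=\pi_1(M)$, with base point on $g$. Let $x,z\in\pi$ be represented by simple closed curves on $T$ which cross once, joined to the base point by a path whose interior misses $T$. They generate a subgroup isomorphic to $\Z\times\Z$. With the convention $[u,v]=uvu^{-1}v^{-1}$, define in $G=\pi*F(a,b)$
$$w=g[a,b]g^{-1},\qquad r_1=a\,wx^{-1}w^{-1},\qquad r_2=b\,wz^{-1}w^{-1}.$$
These relators collapse $G$ onto $\pi$. Indeed, they make $a$ and $b$ simultaneously conjugate to $x$ and $z$. Thus $a$ and $b$ commute, so $w=1$, $a=x$ and $b=z$. The geometric part of the theorem is the following stronger statement, whose proof comes later.

\begin{lemma}\label{real}
The product $M\times[0,1]$ has a handle decomposition relative to $M\times\{0\}$ consisting of two $1$-handles $a,b$ and two $2$-handles whose attaching circles represent $r_1$ and $r_2$.
\end{lemma}

\noindent\textit{Proof of Theorem \ref{main}.} Choose an epimorphism $\psi:\pi\to\Z$ with $\psi(x)=\psi(z)=0$ and $\psi(g)<0$. We use two standard facts about $\pi$. It is freely indecomposable, because $M$ is irreducible with incompressible boundary \cite[Theorem 7.1]{Hem}. It is locally indicable, because $M$ is irreducible and $b_1(M)>0$ \cite{How,BRW}; consequently $\Z\pi$ has no zero divisors \cite{Hig}.

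Let $Y=M\#2(S^1\times S^2)$ be the middle level of the decomposition in Lemma \ref{real}, so that $\pi_1(Y)=G$. Let $C\subset Y$ be the attaching link of the $2$-handles, and let $L\subset M\times\{1\}$ be the dual link, formed by their belt circles. Then $M_L\cong Y$, so $L$ is an R-link. Its components bound the cocores of the handles in $M\times[0,1]$, so they are null-homotopic in $M$.

Suppose that $L$ is slide equivalent to the unlink. A handle slide on a link corresponds to a handle slide on its dual \cite[Section 2]{GST}, and the dual of the unlink consists of the circles $S^1\times\{*\}$ in the two summands $S^1\times S^2$. Therefore $C$ is slide equivalent to the image of these two circles under a diffeomorphism $M\#2(S^1\times S^2)\to Y$. It follows that $(r_1,r_2)$ is $Q$-equivalent to $(\phi(a),\phi(b))$ for an automorphism $\phi$ of $G$. Let $\rho:G\to\pi$ be the retraction with $\rho(a)=x$ and $\rho(b)=z$. It kills $w$, $r_1$ and $r_2$, and hence $\phi(a)$ and $\phi(b)$. By Remark \ref{slides} and Lemma \ref{aut}, $J(r_1,r_2)\in GE_2(\Z\pi)$.

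We now compute this matrix. We have $\rho\,\partial_aw=g(1-z)$ and $\rho\,\partial_bw=g(x-1)$. For either derivative,
$$\rho\,\partial r_1=\partial a-(1-x)\,\rho\,\partial w,\qquad \rho\,\partial r_2=\partial b-(1-z)\,\rho\,\partial w.$$
Hence
$$J(r_1,r_2)=\begin{pmatrix}1&0\\0&1\end{pmatrix}-\begin{pmatrix}1-x\\1-z\end{pmatrix}g\begin{pmatrix}1-z&x-1\end{pmatrix}.$$
This is Cohn's matrix \cite{Coh}, twisted by $g$ in the manner of \cite{BM,Eva}. Since $\psi(g)<0$, its first column $\xi$ satisfies
$$\xi_{\low}=-\begin{pmatrix}1-x\\1-z\end{pmatrix}g(1-z).$$
By Lemma \ref{low} and the absence of zero divisors, some invertible matrix has a row $(\alpha_1,\alpha_2)$ with
$$\alpha_1(1-x)+\alpha_2(1-z)=0.$$
Write $\alpha_i=\sum_h h\,\alpha_{i,h}$, where $h$ runs through representatives of the left cosets of $\langle x,z\rangle$ and $\alpha_{i,h}\in\Z[x^{\pm1},z^{\pm1}]$. For each $h$ we get $\alpha_{1,h}(1-x)+\alpha_{2,h}(1-z)=0$. So $1-z$ divides $\alpha_{1,h}$ and $1-x$ divides $\alpha_{2,h}$. Then the augmentation $\Z\pi\to\Z$ sends $(\alpha_1,\alpha_2)$ to $(0,0)$, which is impossible for a row of an invertible matrix.\hfill$\square$

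\bigskip

It remains to construct the handle decomposition. An attaching circle whose word contains a generator once need not cancel the corresponding $1$-handle, so we must keep track of geometric intersections. The following operation lets us do that.

\begin{remark}\label{reroute}
Consider the level of a $4$-dimensional handle decomposition at which the $2$-handles are attached. Let $A$ be an embedded rectangle in this level whose two long sides are arcs of an attaching circle $\gamma$, and which is otherwise disjoint from all attaching circles. Create a cancelling pair as follows. The $1$-handle $d$ has its feet next to the short sides of $A$. The $2$-handle is attached along the core of $A$, closed up by an arc over $d$, with a framing that agrees with $A$ along the core.

Slide each long side of $A$ over the new $2$-handle. After an isotopy across the corresponding half of $A$, it runs over $d$ instead of along $A$. We call this \emph{rerouting} $\gamma$ along $A$. The $4$-manifold does not change. If $u$ is the word read along $A$, then these two occurrences of $u^{\pm1}$ in $\gamma$ are replaced by $d^{\pm1}$, and the relator $du^{-1}$ is added.
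\end{remark}

\noindent\textit{Proof of Lemma \ref{real}.} Attach a $1$-handle to a collar of $M$, with its feet near the base point. The new level is $Y_1=M\#(S^1\times S^2)$, and $\pi_1(Y_1)=\pi*\langle\omega\rangle$. Let $S$ be the belt sphere of the handle. Let $\gamma_0$ be a circle which represents $\omega$, misses $T$, and crosses $S$ once.

Let $T_0\subset T$ be a regular neighborhood of the curves $x$ and $z$. It is a punctured torus, made of a disk $\Delta$ around their crossing point and two rectangles $A_1,A_2$ attached to $\Delta$ along their short sides. Isotope $T$ in $Y_1$ by a finger move which drags $\Delta$ to the base point and then once along a parallel copy of $\gamma_0^{-1}$. The guiding arc is chosen to miss $\gamma_0$, to meet $T$ only at its initial point, and to cross $S$ once. Keep the same names for the moved surfaces, and take the base point in $\Delta$. The following now hold.

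\noindent (a) The disk $\Delta$ misses $S$. The cores of $A_1$ and $A_2$, closed up in $\Delta$, represent $\omega x\omega^{-1}$ and $\omega z\omega^{-1}$.

\noindent (b) The circle $\kappa=\partial T_0$ represents $[\omega x\omega^{-1},\omega z\omega^{-1}]$. All its intersections with $S$ lie on the long sides of $A_1$ and $A_2$.

\noindent (c) The circle $\kappa$ bounds the disk $D=T-\mathrm{int}\,T_0$, which misses $\gamma_0$.

Join $\gamma_0$ to a point of $\kappa\cap\partial\Delta$ by a band $\beta$ which follows the loop $g$. Since $g$ misses the original torus, we can take $\beta$ disjoint from $S$, and disjoint from $T\cup\gamma_0$ except at its ends. The band sum $\gamma$ of $\gamma_0^{-1}$ and $\kappa$ represents
$$\omega^{-1}g\,[\omega x\omega^{-1},\omega z\omega^{-1}]\,g^{-1}.$$
Shrinking $\kappa$ across $D$ and retracting $\beta$ isotopes $\gamma$ to $\gamma_0^{-1}$. Therefore a $2$-handle attached along $\gamma$, with any framing, cancels the $1$-handle. The resulting $4$-manifold is $M\times[0,1]$.

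Reroute $\gamma$ along $A_1$ and along $A_2$, calling the new $1$-handles $a$ and $b$. The two new $2$-handles represent $a\,\omega x^{-1}\omega^{-1}$ and $b\,\omega z^{-1}\omega^{-1}$. The circle $\gamma$ becomes a circle $\gamma'$ representing $\omega^{-1}g[a,b]g^{-1}$. By (b), $\gamma'$ crosses $S$ exactly once, at the point inherited from $\gamma_0$. Slide the two new $2$-handles over $\gamma'$ until they miss $S$, and cancel $\gamma'$ against the $1$-handle $\omega$. This substitutes $w=g[a,b]g^{-1}$ for $\omega$ in their words, which become $r_1$ and $r_2$.\hfill$\square$

\bigskip

The manifolds $\#k(S^1\times S^2)$ contain no incompressible torus. However, one of the $2$-handles can be used to supply the torus. The resulting link is not an R-link, but it shows that the classification of knots in $\#k(S^1\times S^2)$ with a surgery to another such sum \cite[Theorem 5.1]{MSZ} does not extend to two components, even up to slides.

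\begin{theorem}\label{closed}
The manifold $\#2(S^1\times S^3)$ has a handle decomposition with one $0$-handle, three $1$-handles, two $2$-handles, three $3$-handles and one $4$-handle in which no sequence of isotopies and handle slides produces a cancelling pair.
\end{theorem}

\begin{proof}
We will find a decomposition whose $1$-handles are $x,y,d$ and whose $2$-handles represent
$$s_1=d\,e^{-2},\qquad s_2=[e,x],\qquad\text{where } e=y^{-1}[d,x]y.$$
These relators are adapted from those of \cite{Bar}. We first check that such a decomposition cannot be simplified.

Let $\pi=F(x,y)$, and let $N$ be the kernel of the retraction $\rho:F(x,y,d)\to\pi$ which kills $d$. Modulo $s_1$ and $s_2$, the element $x$ commutes with $e$ and hence with $d$, so $e=d=1$. Thus $s_1$ and $s_2$ normally generate $N$. Their derivatives $\rho\,\partial_d$ form the column
$$\xi=\begin{pmatrix}1-2y^{-1}(1-x)\\(1-x)y^{-1}(1-x)\end{pmatrix},$$
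which up to signs is a lift of the column of Evans used in \cite{Bar}.

Suppose that some slides produce a cancelling pair. Then $(s_1,s_2)$ is $Q$-equivalent to a pair one of whose entries normally generates $N$. Indeed, if a $2$-handle cancels a $1$-handle, its relator is primitive. The quotient by that relator is then free of rank two, and it maps isomorphically onto $\pi$ because free groups of finite rank are Hopfian. If a $2$-handle cancels a $3$-handle, its relator is a consequence of the other one.

The derivative of a normal generator of $N$ is a unit of $\Z\pi$, so it lies in $\pm\pi$ \cite{Hig}. By the formulas in Remark \ref{slides}, $\xi$ is then the first column of a matrix in $GE_2(\Z\pi)$. Apply Lemma \ref{low} with $\psi(x)=0$ and $\psi(y)=1$. We obtain a row $(\alpha_1,\alpha_2)$ of an invertible matrix such that $2\alpha_1=\alpha_2(1-x)$. Map $\Z\pi$ to $\Z[x^{\pm1}]$ by $y\mapsto1$. There $1-x$ divides the image of $\alpha_1$ and $2$ divides the image of $\alpha_2$. So both augmentations are even, a contradiction.

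For the construction, let $V=\natural3(S^1\times B^3)$ have $1$-handles $x,y,e$, and let $S$ be the belt sphere of $e$. Let $T_0\subset\R^2/\Z^2$ be the punctured torus of points $(p,q)$ with $|p|\leq\frac14$ or $|q|\leq\frac14$. Embed $T_0\times[0,3]$ in $\partial V$, away from the handle $y$, so that the circles $q=0$ and $p=0$ represent $e$ and $x$, and so that it meets $S$ exactly where $p=\frac12$.

Let $h$ be the core of a solid torus which meets $T_0\times[0,3]$ in the longitudinal annulus $\partial T_0\times[0,3]$, framed by that annulus. It represents $[e,x]$. Let $\gamma_0$ be the circle $q=0$ in $T_0\times\{0\}$, with the surface framing. A $2$-handle along $\gamma_0$ cancels $e$. Compressing $T_0\times\{0\}$ along $\gamma_0$ shows that $h$ then becomes a $0$-framed unknot. Hence attaching $2$-handles to $V$ along $h$ and $\gamma_0$ gives
$$W=\natural2(S^1\times B^3)\,\natural\,(S^2\times D^2),$$
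which three $3$-handles and a $4$-handle complete to $\#2(S^1\times S^3)$.

After surgery on $h$ alone, the circles $\partial T_0\times\{s\}$ bound disjoint disks, so $T_0\times[0,3]$ extends to an embedded $(\R^2/\Z^2)\times[0,3]$. In it consider the embedded spiral annulus
$$[0,2]\times(\R/\Z)\longrightarrow(\R^2/\Z^2)\times[0,3],\qquad(p,q)\longmapsto\left(p,\,q,\,1+\tfrac p2\right).$$
It is the union of the rectangle $A$ where $|q|\leq\frac18$ and the disk $D$ where $\frac18\leq q\leq\frac78$. Both $A$ and $\kappa=\partial D$ lie in $T_0\times[0,3]\subset\partial V$. The core of $A$ reads $e^2$, the circle $\kappa$ represents $[e^2,x]$, and all points of $\kappa\cap S$ lie on the long sides of $A$.

Join $\gamma_0$ to $\kappa$ by a band which leaves $T_0\times[0,3]$ through the bottom, follows $y^{-1}$ while avoiding $S$ and the solid torus around $h$, and returns along the segment $\{(0,\frac12)\}\times[0,1]$. The band sum $\gamma$ represents $e^{-1}y^{-1}[e^2,x]y$. After surgery on $h$, the disk $D$ gives an isotopy from $\gamma$ to $\gamma_0^{-1}$. So, for the corresponding framing, attaching $2$-handles along $h$ and $\gamma$ also gives $W$.

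Reroute $\gamma$ along $A$, calling the new $1$-handle $d$. This adds the relator $de^{-2}$. It turns $\gamma$ into a circle which represents $e^{-1}y^{-1}[d,x]y$ and crosses $S$ exactly once. Cancelling this circle against the $1$-handle $e$ leaves two $2$-handles with relators $s_1$ and $s_2$.
\end{proof}

\bigskip

\noindent\textit{Comments.} The link $L$ of Theorem \ref{main} becomes slide equivalent to an unlink as soon as a distant $0$-framed unknot is added. To see this, note that if a $2$-handle crosses a belt sphere once and no other $2$-handle meets that sphere, then its dual circle is a distant $0$-framed unknot. Just before the final cancellation in the proof of Lemma \ref{real}, the dual of the three $2$-handles is therefore $L$ together with such an unknot. Just after the two cancelling pairs are created, it is the unlink of three components. These two stages differ only by slides. So in these manifolds slide equivalence is strictly finer than the stable slide equivalence considered in \cite{MSZ,Dia}. This reflects the fact that $J(r_1,r_2)$ becomes a product of elementary matrices in $GL_3(\Z\pi)$.

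The requirement that $g$ miss $T$ is used only to keep the band $\beta$ away from $D$, $A_1$ and $A_2$. It excludes the $3$-torus, although the matrix $J(r_1,r_2)$ lies outside $GE_2$ there too, and we do not know whether the $3$-torus has Generalized Property R. For $M=S^3$ the Jacobian lies in $GL_2(\Z)=GE_2(\Z)$, so this invariant gives no information. The proof does show that an argument for the conjecture in $S^3$ cannot carry over to all irreducible $3$-manifolds, as Property R for knots does.

\end{document}
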